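\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Minimal-mass dynamics with a critical Hardy potential]{Minimal-mass dynamics for nonlinear Schr\"odinger equations with a critical Hardy potential}
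\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the mass-critical equation
$$
i\partial_t u=-\Delta u-\frac{\mu}{|x|^2}u-|u|^{4/N}u,\qquad N\geq3,\quad 0<\mu\leq\frac{(N-2)^2}{4},
$$
where the critical Hardy constant is allowed. We determine the long-time behaviour of every $L^2$ solution whose mass does not exceed that of the ground state of the associated scalar field equation. Such a solution either scatters, or is a ground state standing wave, or is the pseudo-conformal image of one. No symmetry, regularity or decay is assumed, and there is no upper bound on the dimension. We also show that all $L^2$ solutions of the defocusing equation scatter. The proofs rest on a scale-invariant virial identity, truncated by means of the generator of dilations.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the long-time behaviour of solutions to
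\begin{equation}\label{eq:main}
i\partial_tu=-\Delta u-\mu\frac{u}{|x|^2}+\kappa|u|^{4/N}u,\qquad u(0)=u_0\in L^2(\R^N),
\end{equation}
where $N\geq3$, $\kappa=\pm1$ and $0<\mu\leq\mu_c:=\frac{(N-2)^2}{4}$. Our main interest is in the \textit{critical case} $\mu=\mu_c$. In the focusing case $\kappa=-1$, the function $e^{it}Q$ solves the equation whenever $Q$ is a finite-energy solution of the scalar field equation
\begin{equation}\label{eq:Q}
-\Delta Q-\mu\frac{Q}{|x|^2}+Q=|Q|^{4/N}Q\quad\mbox{in }\R^N\setminus\{0\}.
\end{equation}
For $\mu=\mu_c$ and general nonlinearities of Berestycki-Lions type \cite{BL}, ground states were constructed by Bieganowski and Strzelecki \cite{BS}, see also \cite{BS2}. They live in a space $X^1(\R^N)$ strictly larger than $H^1(\R^N)$. For power nonlinearities the ground state is unique, as shown by Mukherjee, Nam and Nguyen \cite{MNN}. From now on $Q$ is the positive ground state of \eqref{eq:Q}.

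There are two basic questions about the role of $Q$ in the dynamics. Is it the \textit{smallest} obstruction to scattering? Is it the \textit{only} obstruction of that size? For $\mu=0$ these are known as the scattering conjecture and the solitary wave conjecture, see \cite{LZ}. The first one was proved by Dodson \cite{D1,D2}. Concerning the second, Merle \cite{Merle} classified the $H^1$ solutions of minimal mass which blow up in finite time, and global solutions with symmetries were treated in \cite{KLVZ,LZ}. Dodson \cite{D3,D4} obtained the classification in $L^2$ for $N\leq15$. Related results for inhomogeneous and Hartree nonlinearities are in \cite{Liu,MMZ}.

In the \textit{subcritical} case $\mu<\mu_c$ the first question was recently answered in \cite{Sub}, together with its defocusing counterpart. The critical case is of a different nature: the quadratic form of the operator does not control the gradient, and the endpoint Strichartz estimate, on which the long-time estimates of \cite{D1} are built, is false \cite{Miz}. On the second question, the results that we know of for $\mu>0$ are those of Csobo and Genoud \cite{CG} ($\mu<\mu_c$) and of \cite{MNN}. They concern solutions which have finite energy and blow up in finite time, and leave open both global solutions and general $L^2$ data.

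We answer both questions for all $0<\mu\leq\mu_c$ and all $N\geq3$. Let $H$ be the Friedrichs extension of $-\Delta-\mu|x|^{-2}$, let $q:=2+\frac4N$ and $f_\lambda:=\lambda^{-N/2}f(\cdot/\lambda)$. Let $(T_-,T_+)$ be the maximal interval of existence of $u$. We say that $u$ \textit{scatters forward} if $T_+=\infty$ and $e^{itH}u(t)$ converges in $L^2$ as $t\to\infty$. Backward scattering is defined likewise. Our main result is the following.

\begin{Th}\label{Th:Main1}
Let $N\geq3$, $0<\mu\leq\mu_c$, $\kappa=-1$ and $\|u_0\|_{L^2}\leq\|Q\|_{L^2}$. Then the solution of \eqref{eq:main} satisfies exactly one of the following.
\begin{enumerate}
\item[(a)] $u$ scatters forward.
\item[(b)] $u(t)=e^{i\gamma+it/\lambda^2}Q_\lambda$ for some $\gamma\in\R$, $\lambda>0$.
\item[(c)] $T:=T_+<\infty$ and, for some $\gamma\in\R$, $\lambda>0$,
$$
u(t,x)=\exp\Big(i\gamma+\frac{i}{\lambda^2(T-t)}-\frac{i|x|^2}{4(T-t)}\Big)Q_{\lambda(T-t)}(x).
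$$
\end{enumerate}
\end{Th}

By time reversal, the only data of mass at most that of $Q$ which fail to scatter in at least one direction are $e^{i\gamma+ib|x|^2}Q_\lambda$, $b\in\R$. For $\mu=\mu_c$ none of them is in $H^1(\R^N)$, by \cite[Theorem 1.1(f)]{BS}. Thus, in the critical case, all $H^1$ data scatter up to \textit{and including} the ground state mass.

Below that mass, and in the defocusing case, we get uniform bounds.

\begin{Th}\label{Th:Main2}
Let $N\geq3$, $0<\mu\leq\mu_c$ and $m>0$. If $\kappa=-1$, assume that $m<\|Q\|_{L^2}$. Then every solution of \eqref{eq:main} with $\|u_0\|_{L^2}\leq m$ is global, scatters in both directions, and satisfies $\|u\|_{L^q(\R\times\R^N)}\leq C(N,\mu,m)$.
\end{Th}

To our knowledge, Theorem \ref{Th:Main1} is new for every $\mu$ in the stated range, and Theorem \ref{Th:Main2} is new for $\mu=\mu_c$. For $\mu<\mu_c$ the scattering statement of Theorem \ref{Th:Main2} is due to \cite{Sub}; we do not use that paper.

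We follow the concentration-compactness and rigidity scheme of \cite{KM,TVZ}. As in \cite{KMVZZ}, and in \cite{BS} for the stationary problem, profiles that move away from the origin solve the equation without the potential, to which \cite{D1,D2} apply. The main new ingredient is in the rigidity step. The virial identity is usually truncated in space and in frequency. We truncate it instead in the spectral variable of the generator of dilations $\Lambda$, and split $u=v+w$ by a single resolvent of $\Lambda$. Bounded functions of $\Lambda$ are known propagation observables in scattering theory, see Soffer \cite{Soffer}. The point here is that $v$ carries the whole singularity at the origin, so that $w$ \textit{does} satisfy an endpoint Strichartz estimate, of the long-time type introduced in \cite{D1}. This estimate and the virial identity close on each other. Since both are scale invariant, no information on the concentration scale of the solution is needed.

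Near the ground state we keep the outline of \cite{D3,D4}: the distance to the ground state is square summable, the scale is almost monotone (an idea going back to Merle and Rapha\"el \cite{MR}), and a regularized energy is almost conserved. We obtain the first property from the new virial identity, and we regularize the energy by averaging in time. This requires only one derivative of the nonlinearity and tolerates the singularity of $Q$, which is why all dimensions are covered.

Sections \ref{sect:2} and \ref{sect:3} contain the functional setting and the variational properties of $Q$. Compactness of minimal non-scattering solutions is established in Section \ref{sect:4}. In Section \ref{sect:5} we introduce the virial identity and prove Theorem \ref{Th:Main2}. Solutions that stay near the ground state are studied in Section \ref{sect:6}, and Theorem \ref{Th:Main1} is proved in Section \ref{sect:7}.

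We write $A\lesssim B$ if $A\leq CB$ for a constant $C$, and $A\approx B$ if also $B\lesssim A$. Functions are complex-valued, $(f,g):=\mathrm{Re}\int f\bar g\,dx$, and $\|\cdot\|_p$ is the norm of $L^p(\R^N)$. For a time interval $I$ we abbreviate $L^p(I\times\R^N)$ to $L^p(I)$ and $L^a(I;L^b(\R^N))$ to $L^aL^b(I)$. We omit $I$ when it is clear. Finally, $2^*:=\frac{2N}{N-2}$, $2_*:=\frac{2N}{N+2}$ and $\langle x\rangle:=1+|x|$.

\section{Functional setting}\label{sect:2}

Let $X^1$ be the completion of $C_0^\infty(\R^N\setminus\{0\})$ in the norm $(\xi(f)+\|f\|_2^2)^{1/2}$, where
$$
\xi(f):=\int_{\R^N}|\nabla f|^2-\mu\frac{|f|^2}{|x|^2}\,dx.
$$
Then $H^1\subset X^1=D(H^{1/2})$, and we put $\xi(f,g):=(H^{1/2}f,H^{1/2}g)$. By \cite{Frank} and scaling (see \cite[Section 2]{BS}), for $2\leq p<2^*$ the embedding $X^1\subset L^p_\loc$ is compact and
\begin{equation}\label{eq:GN}
\|f\|_p\lesssim\xi(f)^{\theta/2}\|f\|_2^{1-\theta},\qquad\theta=\tfrac N2-\tfrac Np.
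\end{equation}
In terms of $\varphi(\sigma,\vartheta):=e^{(N-2)\sigma/2}f(e^\sigma\vartheta)$ we have (cf. \cite[Lemma 2.1]{BS})
\begin{equation}\label{eq:cylinder}
\xi(f)=\int_{\R\times\mathbb S^{N-1}}|\partial_\sigma\varphi|^2+|\nabla_\vartheta\varphi|^2+(\mu_c-\mu)|\varphi|^2\,d\sigma\,d\vartheta.
\end{equation}
The dilations $U_sf:=e^{Ns/2}f(e^s\cdot)$ form a unitary group with generator $\Lambda:=x\cdot\nabla+\frac N2$. By scaling and \eqref{eq:cylinder},
\begin{equation}\label{eq:dil}
H^{1/2}U_s=e^sU_sH^{1/2},\qquad\big\||x|^{-1}(\Lambda-1)f\big\|_2^2\leq\xi(f).
\end{equation}

For $\mu=\mu_c$ the form $\xi$ alone does not control any local norm. As a substitute we use the weight
$$
\Omega(x):=\min\{|x|^{-\beta},|x|^{-2}\},\qquad\beta:=\tfrac{N-1}{N+1}.
$$
Note that $\Omega\leq|x|^{-1}$ and $\Omega\in L^N\cap L^{N+2}$.

\begin{Lem}\label{L:Ehrling}
For every $\eta>0$ there are finitely many $\psi_i\in C_0^\infty(\R^N\setminus\{0\})$ such that
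$$
\|\Omega f\|_2\leq\eta\,\xi(f)^{1/2}+\sum_i|(f,\psi_i)|,\qquad f\in X^1.
$$
\end{Lem}

\begin{proof}
Otherwise there are $f_n$ with $\|\Omega f_n\|_2=1$, $\xi(f_n)\leq\eta^{-2}$ and $f_n\to0$ in the sense of distributions on $\R^N\setminus\{0\}$. By \eqref{eq:cylinder} and Rellich's theorem, $\varphi_n\to0$ in $L^2_\loc$, and $\int|\varphi_n(\sigma,\vartheta)|^2d\vartheta\lesssim1+|\sigma|$. Hence $\|\Omega f_n\|_2^2\leq\int e^{-2(1-\beta)|\sigma|}|\varphi_n|^2\to0$, a contradiction.
\end{proof}

Let $S(I):=L^\infty L^2(I)\cap L^q(I)$. Solutions of
\begin{equation}\label{eq:linear}
i\partial_tu=Hu+G,\qquad G\in L^{q'}(I),
\end{equation}
are understood in the Duhamel sense. They belong to $C(I;L^2)$ and satisfy the Strichartz estimate $\|u\|_{S(I)}\lesssim\|u(t_0)\|_2+\|G\|_{L^{q'}(I)}$. See \cite{BPST} for $\mu<\mu_c$, and \cite{Suzuki,Miz} for $\mu=\mu_c$. By approximation, two such solutions satisfy
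\begin{equation}\label{eq:pairing}
\tfrac{d}{dt}(u_1,iu_2)=(u_1,G_2)-(G_1,u_2),\qquad\mbox{and in particular}\quad\tfrac d{dt}\|u\|_2^2=2(G,iu).
\end{equation}

Put $F(z):=\kappa|z|^{4/N}z$. The following facts follow from the Strichartz estimate by the usual contraction argument, exactly as for $\mu=0$, cf. \cite{KV}.
\begin{itemize}
\item[(W1)] Problem \eqref{eq:main} has a unique maximal solution which lies in $S(I)$ for compact $I\subset(T_-,T_+)$. It conserves the $L^2$ norm. It scatters forward if and only if $\|u\|_{L^q([0,T_+))}<\infty$. One may also prescribe the limit of $e^{itH}u(t)$ at $+\infty$ or $-\infty$ instead of $u(0)$.
\item[(W2)] If $0\in I$ and $\|e^{-itH}u_0\|_{L^q(I)}$ is small enough, then $u$ exists on $I$ and $\|u\|_{L^q(I)}\leq1$.
\item[(W3)] For each $K$ there are $\eta,C>0$ with the following property. Let $t_0\in I$, $f\in L^2$, $\|\tilde u\|_{L^q(I)}\leq K$, and suppose that
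$$
e(t):=\tilde u(t)-e^{-i(t-t_0)H}f+i\int_{t_0}^te^{-i(t-s)H}F(\tilde u)\,ds
$$
satisfies $\|e\|_{S(I)}\leq\eta$. Then the solution with $u(t_0)=f$ exists on $I$ and $\|u-\tilde u\|_{S(I)}\leq C\|e\|_{S(I)}$.
\end{itemize}

Let $Y$ be a normalized spherical harmonic of degree $\ell$ and $\nu:=((\ell+\frac{N-2}2)^2-\mu)^{1/2}$. If $f$ is the product of $Y$ and a radial function, the Hankel transform gives (cf. \cite{BPST})
\begin{equation}\label{eq:Hankel}
e^{-itH}f(r\vartheta)=Y(\vartheta)\,r^{-\frac{N-2}2}\int_0^\infty e^{-it\rho^2}J_\nu(r\rho)a(\rho)\rho\,d\rho,\qquad\int_0^\infty|a|^2\rho\,d\rho=\|f\|_2^2.
\end{equation}
For $t>0$ the corresponding radial kernel is $c_\nu t^{-1}(rr')^{-\frac{N-2}2}e^{i(r^2+r'^2)/4t}J_\nu(rr'/2t)$. A change of variables in it shows that the pseudo-conformal transformation
\begin{equation}\label{eq:pc}
u(t,x)=(T-t)^{-N/2}e^{-\frac{i|x|^2}{4(T-t)}}\,\hat u\Big(\frac1{T-t},\frac x{T-t}\Big),\qquad t<T,
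\end{equation}
preserves the linear equation. It preserves the $L^q$ norm as well, and by Duhamel's formula $u$ solves the equation in \eqref{eq:main} if and only if $\hat u$ does. That equation is also invariant under $u\mapsto U_su(t_0+e^{2s}t)$.

\section{Variational setting}\label{sect:3}

The energy is $E(f):=\frac12\xi(f)+\frac\kappa q\|f\|_q^q$. In this section $\kappa=-1$. We use the following result of \cite{MNN}, whose last section covers $\mu<\mu_c$. Equation \eqref{eq:Q} has a unique positive radial solution $Q\in X^1$, it is radially nonincreasing, and
\begin{equation}\label{eq:sharp}
\frac2q\|f\|_q^q\leq\Big(\frac{\|f\|_2}{\|Q\|_2}\Big)^{4/N}\xi(f),\qquad f\in X^1,
\end{equation}
with equality exactly for the complex multiples of the functions $Q_\lambda$. For $\mu=0$ the same inequality holds with the free ground state $Q^0$, which is an optimizer \cite{Weinstein}. Taking $f=Q^0$ in \eqref{eq:sharp} and using $\xi(Q^0)<\|\nabla Q^0\|_2^2$, we get
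\begin{equation}\label{eq:strict}
\|Q\|_2<\|Q^0\|_2.
\end{equation}
Let $\cO:=\{e^{i\gamma}Q_\lambda:\gamma\in\R,\ \lambda>0\}$ and let $d(f)$ be the $L^2$ distance from $f$ to $\cO$.

\begin{Lem}\label{L:gap}
For every $\delta>0$ there is $c>0$ such that $E(f)\geq c\,\xi(f)$ for all $f\in X^1$ with $\|f\|_2\leq\|Q\|_2$ and $d(f)\geq\delta$.
\end{Lem}

\begin{proof}
Otherwise, after rescaling, there are such $f_n$ with $\xi(f_n)=1$, $E(f_n)\to0$ and $f_n\weakto f$ in $X^1$. Suppose that $f=0$. Take smooth $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1$ has compact support and equals $1$ near $0$. By local compactness,
$$
1=\xi(\chi_1f_n)+\xi(\chi_2f_n)+o(1)\geq\|\nabla(\chi_2f_n)\|_2^2+o(1),\qquad\tfrac2q\|\chi_2f_n\|_q^q\to1.
$$
In view of \eqref{eq:strict}, this contradicts \eqref{eq:sharp} for $\mu=0$. So $f\neq0$ and $\limsup\|f_n-f\|_2<\|Q\|_2$. By the Brezis-Lieb lemma $E(f)+E(f_n-f)\to0$, and both terms are eventually nonnegative. Hence $E(f)=0$, so $f\in\cO$ and $f_n\to f$ in $L^2$, a contradiction.
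\end{proof}

We regard $F'(z)$ as a symmetric real-linear map of $\mathbb C=\R^2$ and put $\cL:=H+1+F'(Q)$. On real and imaginary parts $\cL$ acts as $L_+:=H+1-(q-1)Q^{4/N}$ and $L_-:=H+1-Q^{4/N}$, respectively. Let $f^\perp$ be the $(\cdot,\cdot)$-orthogonal projection of $f$ onto $\{Q,iQ,\Lambda Q\}^\perp$.

\begin{Lem}\label{L:Q}
\begin{enumerate}
\item[(a)] $|\Lambda^kQ|\lesssim\langle x\rangle^kQ$ for $k=1,2$, and $\langle x\rangle^mQ^{2/N}\lesssim\Omega$ for each $m$.
\item[(b)] $\Lambda Q,|x|^2Q\in X^1$, and $\cL(iQ)=0$, $\cL\Lambda Q=-2Q$, $\cL(i|x|^2Q)=-4i\Lambda Q$.
\item[(c)] There are $c,C>0$ such that $(\cL f,f)\geq c\|f^\perp\|_2^2-C|(f,Q)|\,\|f\|_2$ for $f\in X^1$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) Since $Q$ is nonincreasing and lies in $L^{2/\beta}$, we have $Q^{2/N}\lesssim|x|^{-\beta}$. By comparison, $Q$ decays exponentially. This gives the second claim. With $r=e^\sigma$, the function $\varphi=r^{(N-2)/2}Q>0$ solves $\varphi''=A\varphi$, where $A=\mu_c-\mu+r^2-r^2Q^{4/N}=O(\langle r\rangle^2)$. Then $y=\varphi'/\varphi$ solves $y'=A-y^2$ on all of $\R$. Hence $|y|\lesssim\langle r\rangle$, for otherwise $y$ would blow up within unit distance. The first claim follows.

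(b) We have $(H+1)U_sQ=(U_sQ)^{q-1}+(1-e^{2s})U_sQ$. By (a), the right-hand side is differentiable in $s$ with values in $L^{q'}\subset(X^1)^*$. This proves the statements about $\Lambda Q$. The others follow from (a) and a direct computation.

(c) We first show that $\ker L_+=\{0\}$. Since $Q$ minimizes $E$ on its $L^2$ sphere, $\cL\geq0$ on $Q^\perp$. So $L_+$ has at most one negative eigenvalue. For radial functions we argue as in \cite{CGNT}. A nonzero radial $f\in\ker L_+$ is orthogonal to $L_+\Lambda Q=-2Q$ and to $L_+Q=-\frac4NQ^{q-1}$. By Courant's nodal argument it changes sign exactly once, say at $r_0$. Then $fQ(Q^{4/N}-Q(r_0)^{4/N})$ has one sign and integral zero, which is impossible.

On spherical harmonics of degree $\ell\geq1$, $L_+$ is bounded below by
$$
L_1:=-\partial_r^2-\tfrac{N-1}r\partial_r+\tfrac{N-1-\mu}{r^2}+1-(q-1)Q^{4/N}.
$$
Differentiating \eqref{eq:Q}, we see that $\psi:=-Q'\geq0$ satisfies $L_1\psi=2\mu r^{-3}Q>0$. Thus $\psi>0$. The substitution $f=\psi h$ gives $(L_1f,f)\geq\int2\mu r^{-3}Q\psi^{-1}f^2r^{N-1}dr$ for real $f\in C_0^\infty(0,\infty)$. By density and Fatou's lemma, $L_+$ has no kernel in these sectors either.

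Next, $L_-\geq0$ and its kernel is spanned by $Q$. If $f$ is real, $f\perp Q$ and $(L_+f,f)=0$, then $L_+f\in\R Q$, so $f\in\R\Lambda Q$. Hence $\cL$ is positive on $\{Q,iQ,\Lambda Q\}^\perp$. It is coercive there in the norm of $X^1$, because the form $(F'(Q)f,f)$ is compact. Now write $f=f^\perp+a_1iQ+a_2\Lambda Q+a_3Q$. By (b), every term of $(\cL f,f)-(\cL f^\perp,f^\perp)$ contains the factor $a_3$, and Young's inequality gives (c).
\end{proof}

\section{Profile decomposition of non-scattering sequences}\label{sect:4}

A \textit{frame} is a sequence $(y_n,k_n)\in\R^N\times\R^N$ which either vanishes identically or tends to infinity. We call it \textit{centred} or \textit{escaping}, and put $H_\infty:=H$ or $H_\infty:=-\Delta$, respectively. Let
$$
\Gamma_nf(x):=e^{ik_n\cdot x}f(x-y_n),\qquad\g_nu(t,x):=e^{ik_n\cdot x-i|k_n|^2t}u(t,x-y_n-2tk_n),
$$
so that $e^{it\Delta}\Gamma_nf=\g_ne^{it\Delta}f$. Let $\bP_L$ be the projection onto spherical harmonics of degree at most $L$. We start with three observations.

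\textit{High harmonics.} Plancherel's theorem in $t$ and $\int_0^\infty J_\nu(r)^2\frac{dr}r=\frac1{2\nu}$ show that, in \eqref{eq:Hankel}, $\||x|^{-1}e^{-itH}f\|_{L^2(\R)}^2=\frac\pi{2\nu}\|f\|_2^2$ if $\nu>0$. This holds also for $\mu=0$. As in \cite{RS}, we insert these bounds in $e^{-itH}f-e^{it\Delta}f=i\mu\int_0^te^{i(t-s)\Delta}|x|^{-2}e^{-isH}f\,ds$ and use the Christ-Kiselev lemma \cite{CK}. For $L\geq1$ we get
\begin{equation}\label{eq:high}
\|(e^{-itH}-e^{it\Delta})(1-\bP_L)f\|_{S(\R)}\lesssim L^{-1/2}\|f\|_2.
\end{equation}
By duality and the same lemma, on the range of $1-\bP_L$ the two Duhamel operators differ by $O(L^{-1/2})$ as maps from $L^{q'}(\R)$ to $S(\R)$.

\textit{Low harmonics.} Fix $Y$ and write \eqref{eq:Hankel} as $Y(\vartheta)\sum_{j\in\mathbb Z}u^j(t,r)$, where $u^j$ comes from $2^j\leq\rho<2^{j+1}$. Let $\alpha_j$ be the norm of this part of $a$. Since $|J_\nu(r)|\lesssim\langle r\rangle^{-1/2}$, the norms of $u^0(\cdot,r)$ in $L^2_t$ and $L^\infty_t$ are $O(r^{-\frac{N-2}2}\langle r\rangle^{-1/2}\alpha_0)$. By scaling,
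\begin{equation}\label{eq:low}
r^{N/q}\|u^j(\cdot,r)\|_{L^q_t}\lesssim\varpi(2^jr)\,\alpha_j,\qquad\varpi(r):=r^{\frac2{N+2}}\langle r\rangle^{-1/2}.
\end{equation}
As $N\geq3$, the function $\varpi$ decays like a power both at $0$ and at $\infty$.

\textit{Escaping frames.} For such a frame, fixed $L$, $\psi\in L^2$ and a compact set $K\subset\R^{1+N}$,
\begin{equation}\label{eq:escape}
\|\bP_L\Gamma_n\psi\|_2\to0,\qquad\sup\big\{\|\bP_L\g_n\Psi\|_{L^{q'}(\R)}:\ \mathrm{supp}\,\Psi\subset K,\ \|\Psi\|_{L^2(\R)}\leq1\big\}\to0.
\end{equation}
Indeed, $\bP_L$ has a bounded kernel on the sphere. So it has small norm on $L^p$ functions, $1<p<\infty$, supported in a cone of small aperture. For the first claim apply this to compactly supported $\psi$ if $|y_n|\to\infty$, and on the Fourier side if $|k_n|\to\infty$. For the second, note that $|y_n+2tk_n|\to\infty$ in measure on bounded intervals, and use H\"older's inequality in $t$.

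\begin{Lem}\label{L:frames}
Let a frame be given.
\begin{enumerate}
\item[(a)] For $\psi\in L^2$, $\Psi\in L^{q'}(\R)$ and $\tau_n\in\R$, the following tend to $0$ in $S(\R)$:
$$
e^{-itH}\Gamma_n\psi-\g_ne^{-itH_\infty}\psi,\qquad\int_{\tau_n}^te^{-i(t-s)H}\g_n\Psi\,ds-\g_n\int_{\tau_n}^te^{-i(t-s)H_\infty}\Psi\,ds.
$$
\item[(b)] If $u_n$ solve \eqref{eq:linear} on $\R$ with $\|u_n(0)\|_2+\|G_n\|_{L^{q'}(\R)}\lesssim1$, then $(\g_n^{-1}u_n)$ is precompact in $L^2_\loc(\R^{1+N})$.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (a) is trivial for a centred frame. For an escaping one it follows from \eqref{eq:high}, its inhomogeneous version, \eqref{eq:escape} and density.

For (b), split $\R$ into $m$ intervals on which $\|G_n\|_{L^{q'}}\lesssim m^{-1/q'}$. On each of them $u_n$ is within $O(m^{-1/q'})$ of a homogeneous solution in $L^\infty L^2$. So we may assume that $u_n=e^{-itH}f_n$. By local smoothing, $f\mapsto e^{it\Delta}f$ is compact from $L^2$ to $L^2_\loc$. In view of \eqref{eq:high}, it remains to treat $\g_n^{-1}\bP_Lu_n$ for fixed $L$. For an escaping frame it tends to $0$ in $L^2_\loc$, by the dual form of \eqref{eq:escape}. For a centred frame we may take one harmonic and $f_n\weakto0$. Then $u_n^j(t,r)\to0$ boundedly in $t$, for all $j$ and $r$. We conclude by \eqref{eq:low} and dominated convergence, since $|x|^{-N/q}\in L^2_\loc$.
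\end{proof}

\begin{Lem}\label{L:inverse}
Let $(f_n)$ be bounded in $L^2$ and $\|e^{-itH}f_n\|_{L^q(\R)}\geq\eta>0$. Then, along a subsequence, there are $s_n,t_n\in\R$ and a frame such that $\Gamma_n^{-1}e^{-it_nH}U_{s_n}f_n\weakto\phi\neq0$ in $L^2$.
\end{Lem}

\begin{proof}
We may assume that $e^{-it_nH}U_{s_n}f_n\weakto0$ for all $(s_n,t_n)$, since otherwise the centred frame works. Fix a harmonic $Y$ and put $h_n(r):=r^{N/q}\|\sum_ju_n^j(\cdot,r)\|_{L^q_t}$ for the corresponding component of $f_n$. By \eqref{eq:low}, $(h_n)$ is bounded in $L^2(dr/r)$. By our assumption $\sup_t|u^j_n(t,1)|\to0$ for each $j$. Together with the $L^2_t$ bound and \eqref{eq:low}, this gives $h_n(1)\to0$. The same is true after any rescaling of $f_n$, so $\sup_rh_n\to0$. Thus $h_n\to0$ in $L^q(dr/r)$, and $\|e^{-itH}\bP_Lf_n\|_{L^q(\R)}\to0$ for every $L$.

By \eqref{eq:high}, for large $L$ and $n$ we have $\|e^{it\Delta}(1-\bP_L)f_n\|_{L^q(\R)}\geq\eta/2$. The inverse Strichartz inequality for $e^{it\Delta}$ (see \cite{BV,KV}) gives $s_n,t_n,y_n,k_n$ such that a subsequence of $\Gamma_n^{-1}e^{it_n\Delta}U_{s_n}(1-\bP_L)f_n$ converges weakly to some $\psi$ with $\|\psi\|_2\geq c$. Here $c>0$ depends only on $\eta$ and $\sup\|f_n\|_2$. For $L$ large, \eqref{eq:high} now yields
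$$
\liminf_{n\to\infty}\big(e^{-it_nH}U_{s_n}f_n,(1-\bP_L)\Gamma_n\psi\big)>0.
$$
By our assumption $(y_n,k_n)$ has no bounded subsequence. So the frame is escaping, and by \eqref{eq:escape} we may drop $\bP_L$.
\end{proof}

Let $m_c$ be the supremum of those $m$ for which all solutions with $\|u_0\|_2\leq m$ are global and uniformly bounded in $L^q(\R)$. By (W2), $m_c>0$. Let $m_\infty:=\|Q^0\|_2$ if $\kappa=-1$ and $m_\infty:=\infty$ if $\kappa=1$. Dodson's theorems \cite{D1,D2} state that for $\mu=0$ every solution with $\|u_0\|_2<m_\infty$ is global and lies in $L^q(\R)$.

\begin{Th}\label{Th:PS}
Suppose that $m_c<m_\infty$. Let $u_n$ be maximal solutions with $\limsup\|u_n\|_{L^\infty L^2}\leq m_c$. Let $\tau_n$ be times such that the $L^q$ norms of $u_n$ over $\{t\leq\tau_n\}$ and over $\{t\geq\tau_n\}$, possibly infinite, both tend to $\infty$. Then a subsequence of $U_{s_n}u_n(\tau_n)$ converges in $L^2$ for suitable $s_n$.
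\end{Th}

\begin{proof}
By (W2), Lemma \ref{L:inverse} applies to $u_n(\tau_n)$. After rescaling $u_n$ and translating it in time, we may assume that
$$
e^{i\tau_nH}u_n(\tau_n)=\Gamma_n\phi+r_n,\qquad\phi\neq0,\qquad\Gamma_n^{-1}r_n\weakto0,\qquad\tau_n\to\tau\in[-\infty,\infty].
$$
Then $\limsup\|r_n\|_2^2\leq m_c^2-\|\phi\|_2^2$. Hence, for large $n$, the solutions $b_n$ with $b_n(\tau_n)=e^{-i\tau_nH}r_n$ are global and bounded in $S(\R)$.

\textbf{Step 1.} \textit{$\g_n^{-1}b_n\to0$ in $L^2_\loc$.} By Lemma \ref{L:frames}(b) this sequence is precompact. Let $b\in S(\R)$ be the limit of a subsequence. Then $F(\g_n^{-1}b_n)\weakto F(b)$ in $L^{q'}(\R)$. Pair Duhamel's formula for $b_n$ with $e^{-itH}\Gamma_n\psi$, where $\psi\in L^2$. By Lemma \ref{L:frames}(a),
$$
\big(\g_n^{-1}b_n(t),e^{-itH_\infty}\psi\big)=\int_{\tau_n}^t\big(-iF(\g_n^{-1}b_n),e^{-isH_\infty}\psi\big)\,ds+o(1).
$$
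Since $e^{-isH_\infty}\psi\in L^q(\R)$, we get $b(t)=-i\int_\tau^te^{-i(t-s)H_\infty}F(b)\,ds$. By uniqueness $b=0$.

\textbf{Step 2.} \textit{The frame is centred and $\|\phi\|_2=m_c$.} If not, then by Dodson's theorems or by the definition of $m_c$, the solution of
$$
a(t)=e^{-itH_\infty}\phi-i\int_\tau^te^{-i(t-s)H_\infty}F(a)\,ds
$$
is global and lies in $L^q(\R)$. Put $\tilde u_n:=\g_na+b_n$. We have
$$
|F(\tilde u_n)-F(\g_na)-F(b_n)|\lesssim|\g_na|\,|b_n|^{4/N}+|\g_na|^{4/N}|b_n|,
$$
and by Step 1 the right-hand side tends to $0$ in $L^{q'}(\R)$. Together with Lemma \ref{L:frames}(a), this shows that the error of $\tilde u_n$ in (W3), with $t_0=\tau_n$ and $f=u_n(\tau_n)$, tends to $0$. Thus $(u_n)$ is bounded in $L^q(\R)$, a contradiction.

By Step 2, $r_n\to0$ in $L^2$. If $\tau=\pm\infty$, then (W2) bounds $u_n$ on one side of $\tau_n$. So $\tau$ is finite and $u_n(\tau_n)\to e^{-i\tau H}\phi$.
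\end{proof}

We call a solution \textit{almost periodic} if there is a compact set $K\subset L^2$ such that $u(t)\in\bigcup_sU_sK$ for all $t\in[0,T_+)$.

\begin{Cor}\label{C:ap}
If $m_c<m_\infty$, then there is a solution with $\|u_0\|_2=m_c$ which does not scatter forward, and every such solution is almost periodic.
\end{Cor}

\begin{proof}
Take solutions with $L^2$ norm at most $m_c+\frac1n$ and $L^q$ norm at least $n$ on each side of some time $\tau_n$. By (W3), the limit given by Theorem \ref{Th:PS} generates a solution which does not scatter forward. For the second claim apply the theorem with $u_n=u$ and any $\tau_n\to T_+$.
\end{proof}

\section{The virial identity and scattering}\label{sect:5}

For $R\geq10$ we define
$$
\Pi:=R(R+1-\Lambda)^{-1}=R\int_0^\infty e^{-(R+1)s}U_s\,ds,\qquad\cB:=\frac R2\,\mathrm{p.v.}\int_\R\frac{e^{-R|s|}}{\sinh s}\,U_s\,ds.
$$
Both operators commute with dilations. For $f\in L^2$, the functions $v=\Pi f$ and $w=f-v$ satisfy
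\begin{equation}\label{eq:vw}
\Lambda v=v-Rw,\qquad\big\||x|^{-1}w\big\|_2\leq R^{-1}\xi(v)^{1/2}\quad\mbox{if }v\in X^1,
\end{equation}
where we used \eqref{eq:dil}. The implicit constants in this section do not depend on $R$ or on the time interval.

\begin{Lem}\label{L:operators}
\begin{enumerate}
\item[(a)] $\Pi$ and $R^{-1}\cB$ are uniformly bounded on $L^p$ for $2_*\leq p\leq2^*$, on $L^2(|x|^{2\alpha}dx)$ for $|\alpha|\leq2$, and on $L^2(\Omega^2dx)$. On $L^2$, $\Pi$ is a contraction and $\cB$ is skew-adjoint. As $R\to\infty$, we have $\Pi f\to f$ in $L^2$, and $\cB f\to\Lambda f$ if also $\Lambda f\in L^2$.
\item[(b)] Let $(\cW,\cW')$ be $(L^{2^*},L^{2_*})$ or $(L^2(|x|^{-2}dx),L^2(|x|^2dx))$. If $w\in\cW$ and $G,\Lambda G\in\cW'$, then
$$
\|\cB f-v\|_\cW\lesssim R\|w\|_\cW,\qquad|(\cB f-\Lambda v,G)|\lesssim\|\Lambda G\|_{\cW'}\|w\|_\cW.
$$
\end{enumerate}
\end{Lem}

\begin{proof}
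(a) In the variable $\log|x|$, each of the first two spaces is isometric to a space $L^p(\R\times\mathbb S^{N-1})$, on which $U_s$ acts as a translation multiplied by $e^{\theta s}$, with $|\theta|\leq2$. The kernel $e^{-R|s|+\theta s}/\sinh s$ differs from $s^{-1}\mathbf 1_{|s|<1/R}$ by a function bounded in $L^1$. So the bound for $\cB$ follows from that for the truncated Hilbert transform. The space $L^2(\Omega^2dx)$ is the sum of two of the power-weighted spaces. The remaining claims are immediate.

(b) By \eqref{eq:vw}, $U_sv=e^sv-R\int_0^se^{s-\sigma}U_\sigma w\,d\sigma$. Therefore $\cB v=v-R\cK w$, where
$$
\cK:=\frac R2\int_\R\frac{e^{-R|s|}}{\sinh s}\int_0^se^{s-\sigma}U_\sigma\,d\sigma\,ds=\int_\R U_\sigma\,d\pi(\sigma).
$$
Here $\pi$ is a probability measure with $\int|\sigma|e^{2|\sigma|}d\pi\lesssim R^{-1}$. Thus
$$
\cB f-v=\cB w-R\cK w,\qquad\cB f-\Lambda v=\cB w-R(\cK-1)w.
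$$
The first estimate follows from (a). Since $\|U_sG-G\|_{\cW'}\leq|s|e^{2|s|}\|\Lambda G\|_{\cW'}$, we have $\|\cB G\|_{\cW'}+R\|(\cK^*-1)G\|_{\cW'}\lesssim\|\Lambda G\|_{\cW'}$. This gives the second estimate.
\end{proof}

The kernel of $\cB$ is chosen so that the following identity is exact.

\begin{Lem}\label{L:virial}
Let $u$ solve \eqref{eq:linear} on $I=[t_1,t_2]$, and let $v=\Pi u$, $w=u-v$. Then $D^2:=\int_I\xi(v)\,dt$ is finite, and
\begin{gather}
\tfrac12(\cB u,iu)\Big|_{t_1}^{t_2}=\int_I\xi(v)+(\cB u,G)\,dt,\label{eq:virial}\\
\|w\|_{L^2L^{2^*}}\lesssim\|u(t_1)\|_2+R^{-1/2}D+\|(1-\Pi)G\|_{L^2L^{2_*}+L^{q'}},\label{eq:endpoint}\\
\|u\|_{L^q(I)}^q\lesssim\|u\|_{L^\infty L^2}^{4/N}\big(D^2+\|w\|_{L^2L^{2^*}}^2\big).\label{eq:Lq}
\end{gather}
\end{Lem}

\begin{proof}
\textbf{Step 1.} Assume first that $u(t_1)\in D(H)$ and $G\in C(I;D(H))$. Then $\frac12\frac d{dt}(\cB u,iu)=(\cB u,Hu+G)$. Put $g:=H^{1/2}u$. By \eqref{eq:dil}, $(U_su,Hu)=e^s(U_sg,g)$, and $(U_sg,g)$ is even in $s$. Moreover $k:=H^{1/2}v=R(R-\Lambda)^{-1}g$. Hence
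$$
(\cB u,Hu)=R\int_0^\infty e^{-Rs}(U_sg,g)\,ds=(k,k-R^{-1}\Lambda k)=\xi(v).
$$
In general we approximate $u(t_1)$ in $L^2$ and $G$ in $L^{q'}$. The identity applied to differences shows that the corresponding functions $v$ converge in $L^2(I;X^1)$. This proves \eqref{eq:virial}, and the proof is valid also for $\mu=0$.

\textbf{Step 2.} Let $\Psi\in C_0^\infty(I\times\R^N)$ with $\|\Psi\|_{L^2L^{2_*}}=1$, and solve the \textit{free} equation $i\partial_t\zeta=-\Delta\zeta+\Psi$, $\zeta(t_2)=0$. By \cite{KT}, $\zeta$ is bounded in $S(I)\cap L^2L^{2^*}$. So \eqref{eq:virial} for $\mu=0$ and Lemma \ref{L:operators}(a) give $\|\nabla\Pi\zeta\|_{L^2(I)}^2\lesssim R$. We have $|\nabla|\Pi=R(R-\Lambda)^{-1}|\nabla|$ and $|\nabla|\Pi^*=R(R+2+\Lambda)^{-1}|\nabla|$. Thus $\|\nabla\Pi^*\zeta\|_2\leq\|\nabla\Pi\zeta\|_2$ by the spectral theorem. Using also Hardy's inequality for $\Pi\zeta$ and \eqref{eq:vw} for $\zeta-\Pi\zeta$, we obtain
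\begin{equation}\label{eq:zeta}
\|\nabla\Pi^*\zeta\|_{L^2(I)}+\big\||x|^{-1}\zeta\big\|_{L^2(I)}\lesssim R^{1/2}.
\end{equation}
For regular $u$ as in Step 1, the relation $H\Lambda=(\Lambda+2)H$ gives $\Pi Hu=Hv-\frac2R\Pi Hv$. Hence
$$
i\partial_tw=Hw+\tfrac2R\Pi Hv+(1-\Pi)G.
$$
Testing with $\zeta$ we find
$$
\int_I(w,\Psi)\,dt=(iw,\zeta)\big|_{t=t_1}+\int_I-\mu\Big(\frac w{|x|},\frac\zeta{|x|}\Big)+\frac2R\xi(v,\Pi^*\zeta)+\big((1-\Pi)G,\zeta\big)\,dt.
$$
This extends to general $u$ by the same approximation. By \eqref{eq:vw} and \eqref{eq:zeta}, the first two terms under the integral contribute $O(R^{-1/2}D)$. This proves \eqref{eq:endpoint}. Finally, \eqref{eq:Lq} follows from \eqref{eq:GN} for $v$ and H\"older's inequality for $w$.
\end{proof}

\begin{Prop}\label{P:rigidity}
Let $u$ be an almost periodic solution. Suppose that there is $c>0$ such that, for all large $R$, $E(\Pi u(t))\geq c\,\xi(\Pi u(t))$ for a.e. $t\in[0,T_+)$. Then $u$ scatters forward.
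\end{Prop}

\begin{proof}
Let $I\subset[0,T_+)$ be a compact interval. Constants may depend on $\|u_0\|_2$. With the notation of Lemma \ref{L:virial}, put
$$
a:=|v|+|w|,\qquad W:=\|w\|_{L^2L^{2^*}},\qquad Z:=\|a^{4/N}w\|_{L^2L^{2_*}}.
$$
The quantities $D$, $W$ and $Z$ are finite, since $F(u)\in L^{q'}(I)$.

\textbf{Step 1.} \textit{Estimates of $W$ and $Z$.} Let $\eta\in(0,1)$. By almost periodicity, $|u|\leq C_\eta|x|^{-N/2}+\varrho$ with $\|\varrho\|_{L^\infty L^2}^{4/N}\leq\eta$. The operator $\Pi$ preserves positivity and $\Pi|x|^{-N/2}\leq|x|^{-N/2}$, so $a$ obeys a bound of the same form. Consequently $a^{4/N}\leq\varrho_1+C_\eta|x|^{-1}a^{2/N}$ with $\|\varrho_1\|_{L^\infty L^{N/2}}\lesssim\eta$. By H\"older's inequality and \eqref{eq:vw},
\begin{equation}\label{eq:Z}
Z\lesssim\eta W+C_\eta R^{-1}D.
\end{equation}
Write $F(u)=G_0+G_1$ with $G_0:=F(v)$. Then $|G_1|\lesssim a^{4/N}|w|$. By \eqref{eq:GN}, $\|F(v)\|_{2_*}\lesssim\xi(v)^{1/2}$. By the chain rule and \eqref{eq:vw}, $|\Lambda G_0|\lesssim|v|^{4/N}(|v|+R|w|)$. Thus, in the norm of $L^2L^{2_*}$,
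$$
\|G_0\|\lesssim D,\qquad\|\Lambda G_0\|\lesssim D+RZ,\qquad\|G_1\|\lesssim Z.
$$
Since $(1-\Pi)G_0=R^{-1}\Pi(1-\Lambda)G_0$, estimate \eqref{eq:endpoint} gives $W\lesssim1+R^{-1/2}D+Z$. For small $\eta$ and $R\geq(C_\eta/\eta)^2$ we combine this with \eqref{eq:Z} and get
\begin{equation}\label{eq:WZ}
W\lesssim1+R^{-1/2}D,\qquad Z\lesssim\eta\,(1+R^{-1/2}D).
\end{equation}

\textbf{Step 2.} \textit{Estimate of $D$.} We decompose
$$
(\cB u,F(u))=(\Lambda v,F(v))+(\cB u-\Lambda v,G_0)+(\cB u-v,G_1)+(v,G_1).
$$
Integration by parts gives $\xi(v)+(\Lambda v,F(v))=2E(v)$. Also $|v||G_1|\lesssim(|G_0|+a^{4/N}|w|)|w|$. So, by Lemma \ref{L:operators}(b), the time integrals of the last three terms are $O((D+RZ)W)$. Now \eqref{eq:virial} and \eqref{eq:WZ} yield
$$
cD^2\leq\int_IE(v)\,dt\lesssim R+(D+RZ)W\lesssim R+(\eta+R^{-1/2})D^2.
$$
Fix $\eta$ small and then $R$ large. We obtain $D^2\lesssim R$ and $W\lesssim1$. By \eqref{eq:Lq}, $\|u\|_{L^q(I)}$ is bounded independently of $I$.
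\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Main2}]
Suppose that $m_c<\infty$ and $\kappa=1$, or that $m_c<\|Q\|_2$ and $\kappa=-1$. By \eqref{eq:strict}, $m_c<m_\infty$. Let $u$ be the solution from Corollary \ref{C:ap}. Since $\|\Pi u\|_2\leq m_c$, the hypothesis of Proposition \ref{P:rigidity} holds, trivially for $\kappa=1$ and by \eqref{eq:sharp} for $\kappa=-1$. So $u$ scatters forward, a contradiction.
\end{proof}

\section{Solutions close to the ground state}\label{sect:6}

From now on $\kappa=-1$. The aim of this section is the following result.

\begin{Prop}\label{P:trapped}
There is $\delta>0$ with the following property. If $u$ is a maximal solution with $\|u_0\|_2=\|Q\|_2$ and $0<d(u(t))\leq\delta$ on $[0,T_+)$, then $T_+<\infty$. Moreover, there are $\gamma(t),\lambda(t)$ such that
$$
\|u(t)-e^{i\gamma(t)}Q_{\lambda(t)}\|_2+\frac{\lambda(t)^2}{T_+-t}\to0\quad\mbox{as }t\to T_+.
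$$
\end{Prop}

We fix such a solution and decrease $\delta$ finitely many times. Until the last proof of this section, implicit constants are independent of $u$ and $\delta$.

\subsection{Modulation}

Put $t_0:=0$. Given $t_j$, let $e^{i\gamma_j}Q_{\lambda_j}$ be a point of $\cO$ nearest to $u(t_j)$, and set
$$
d_j:=d(u(t_j)),\qquad t_{j+1}:=t_j+\lambda_j^2,\qquad I_j:=[t_j,t_{j+1}].
$$
By (W3), $u$ exists on $I_j$ and differs by $O(d_j)$ in $S(I_j)$ from the standing wave with scale $\lambda_j$ and phase $\gamma_j+(t-t_j)/\lambda_j^2$. The same argument backward in time shows that $d(u(t))\approx d_j$ on $I_j$. Since $iQ$ and $\Lambda Q$ are linearly independent, for a suitable choice of $\gamma_j$ modulo $2\pi$,
\begin{equation}\label{eq:steps}
|\lambda_{j+1}/\lambda_j-1|+|\gamma_{j+1}-\gamma_j-1|\lesssim d_j.
\end{equation}
Also $\|u\|_{L^q(I_j)}\gtrsim1$, so $T_+=\sum_j\lambda_j^2$.

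On $I_j$ we pass from the scale and phase of the $j$-th standing wave to those of the next one, using a fixed smooth cut-off function of $(t-t_j)/\lambda_j^2$ which is constant near $0$ and $1$. This defines smooth functions $\lambda(t),\gamma(t)$. The quantities $a_1:=\lambda^2\gamma'-1$ and $a_2:=\lambda\lambda'$ satisfy $|a_k|+\lambda^2|a_k'|\lesssim d_j$ on $I_j$. Put
$$
P:=e^{i\gamma}Q_\lambda,\qquad\eps:=u-P,\qquad M:=\lambda^{-2}(a_1P+ia_2\Lambda P),\qquad y:=x/\lambda,\qquad\omega:=\lambda^{-1}\Omega(y).
$$
Then $\partial_tP=i\lambda^{-2}P+iM$ and, with $V:=F'(P)$,
\begin{equation}\label{eq:eps}
i\partial_t\eps=H\eps+G,\qquad G:=F(P+\eps)-F(P)+M=:V\eps+\cR+M.
\end{equation}
Since $\|\omega\|_{L^{N+2}(I_j)}\approx1$ and $\|u\|_2=\|P\|_2$, we have
\begin{equation}\label{eq:local}
\|\eps\|_{S(I_j)}+\|\omega\eps\|_{L^2(I_j)}\lesssim d_j,\qquad-2(P,\eps)=\|\eps\|_2^2.
\end{equation}
By Lemma \ref{L:Q}(a), $|V|+|x\cdot\nabla V|\lesssim\omega^2$. Distinguishing the cases $|\eps|\leq|P|/2$ and $|\eps|>|P|/2$, and likewise for $z\in\mathbb C$, one checks that
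\begin{align}
|\cR|&\lesssim|P|^{\frac2N}|\eps|^{1+\frac2N}+|\eps|^{1+\frac4N},\label{eq:T1}\\
|P|\,\big|\cR-\tfrac12F''(P)[\eps,\eps]\big|&\lesssim|P|^{\frac2N}|\eps|^{2+\frac2N},\label{eq:T2}\\
|P|\,|F'(P+z)-F'(P)|&\lesssim|P|^{\frac4N}|z|+|P|^{\frac2N}|z|^{1+\frac2N}.\label{eq:T3}
\end{align}
By H\"older's inequality,
\begin{equation}\label{eq:cubic}
\|\cR\|_{L^{q'}(I_j)}\lesssim d_j^{1+\frac2N},\qquad\big\|\omega|\eps|^{2+\frac2N}\big\|_{L^1(I_j)}\lesssim d_j^{2+\frac2N},\qquad\|G\|_{L^{q'}(I_j)}+\|G\|_{L^2L^{2_*}(I_j)}\lesssim d_j.
\end{equation}
For the last bound we used that $S$ embeds in $L^{2(N+4)/N}L^{2(N+4)/(N+2)}$.

\subsection{The distance to the ground state is square summable}

\begin{Lem}\label{L:summable}
We have $\sum_{k\geq j}d_k^2\lesssim\min\{d_j,(j+1)^{-1}\}$. Moreover, $b:=(\Lambda P,i\eps)$ satisfies $b\leq Cd_j^2$ on $I_j$.
\end{Lem}

\begin{proof}
Let $v:=\Pi\eps$, $w:=\eps-v$ and $\Phi:=b+\frac12(\cB\eps,i\eps)$. On $I_j$ put $n^2:=\xi(v)+\lambda^{-2}d_j^2$.

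\textbf{Step 1.} \textit{The derivative of $\Phi$.} By Lemma \ref{L:Q}(b), $(H+\lambda^{-2}+V)\Lambda P=-2\lambda^{-2}P$. Also $(\Lambda P,M)=0$. Hence \eqref{eq:pairing}, \eqref{eq:virial} and \eqref{eq:local} give
$$
\Phi'=\lambda^{-2}\|\eps\|_2^2+\xi(v)+(\Lambda P,\cR)+(\cB\eps,V\eps)+(\cB\eps,\cR)+\big((\Lambda-\cB)M,\eps\big).
$$
By Lemma \ref{L:operators}(a) the last term is $o_R(1)n^2$, where $o_R(1)\to0$ as $R\to\infty$. We call a term \textit{negligible} if the integral of its modulus over $I_j$ is $O(Rd_j^{2+2/N})$. By \eqref{eq:cubic}, $(\cB\eps,\cR)$ is negligible. By \eqref{eq:T2}, up to a negligible term $(\Lambda P,\cR)$ equals
$$
\tfrac12\big(F''(P)[\Lambda P,\eps],\eps\big)=\tfrac12\big((x\cdot\nabla V+2V)\eps,\eps\big).
$$
We have $\|\omega v\|_2\lesssim n$ by \eqref{eq:GN}, and $\|\omega w\|_2\leq\||x|^{-1}w\|_2\leq n/R$ by \eqref{eq:vw}. So we may replace $\eps$ by $v$ here at the cost $O(n^2/R)$. Next,
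$$
(\cB\eps,V\eps)=(\Lambda v,Vv)+(\cB\eps-\Lambda v,Vv)+(\cB\eps-v,Vw)+(v,Vw).
$$
The first term equals $-\frac12((x\cdot\nabla V)v,v)$. We have $\||x|\Lambda(Vv)\|_2\lesssim n$ and $\||x|Vw\|_2\lesssim n/R$, so the other terms are $O(n^2/R)$ by Lemma \ref{L:operators}(b). Altogether, up to negligible terms,
$$
\Phi'=\mathcal Q+o_R(1)n^2,\qquad\mathcal Q:=\lambda^{-2}\|\eps\|_2^2+\xi(v)+(Vv,v).
$$

\textbf{Step 2.} \textit{$\mathcal Q\gtrsim n^2$ for large $R$ and small $\delta$.} By symmetry we may assume that $P=Q$ at the given time. By \eqref{eq:vw}, $(v,w)=R^{-1}\|v\|_2^2\geq0$ and $|(w,Q)|\lesssim d_j/R$. With \eqref{eq:local} this gives $|(v,Q)|\lesssim(\delta+R^{-1})d_j$. By Lemma \ref{L:Q}(c),
$$
\mathcal Q\geq(\cL v,v)+\|w\|_2^2\geq c\|\eps^\perp\|_2^2-C(\delta+R^{-1})d_j^2.
$$
The $Q$-component of $\eps$ is $O(d_j^2)$, and $iQ$, $\Lambda Q$ are tangent to $\cO$. Hence $d(u)\leq\|\eps^\perp\|_2+Cd_j^2$, and so $\mathcal Q\gtrsim d_j^2$. On the other hand, $\mathcal Q\geq\frac12\xi(v)-Cd_j^2$ by \eqref{eq:GN}. The claim follows.

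\textbf{Step 3.} Fix $R$ large and then $\delta$ small. By Steps 1 and 2,
$$
\Phi(t_{j+1})-\Phi(t_j)\gtrsim d_j^2,\qquad\Phi(t)\leq\Phi(t_{j+1})+d_j^2\quad\mbox{for }t\in I_j.
$$
Since $|\Phi|\lesssim d_j\leq\delta$ on $I_j$, the series $\sum d_j^2$ converges. Therefore $\Phi(t_j)$ increases to $0$, and $\theta_j:=\sum_{k\geq j}d_k^2\lesssim-\Phi(t_j)\lesssim d_j$. Thus $\theta_j-\theta_{j+1}\gtrsim\theta_j^2$. This gives $\theta_{j+1}^{-1}-\theta_j^{-1}\gtrsim1$ and $\theta_j\lesssim(j+1)^{-1}$. Finally, $b\leq\Phi+Cd_j^2\leq(C+1)d_j^2$ on $I_j$.
\end{proof}

\subsection{The scale is almost decreasing}

\begin{Lem}\label{L:monotone}
$\lambda_k\lesssim\lambda_j$ for all $k\geq j$.
\end{Lem}

\begin{proof}
Let $\psi:=|y|^2P$. On $I_j$ we have $\|\partial_t\psi-i\lambda^{-2}\psi\|_2\lesssim\lambda^{-2}d_j$, and $(i\psi,M)=-\||x|Q\|_2^2\,\lambda'/\lambda$. By \eqref{eq:pairing} and Lemma \ref{L:Q}(b),
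$$
\frac d{dt}\Big((\psi,\eps)+\big\||x|Q\big\|_2^2\log\lambda\Big)=4\lambda^{-2}b+(i\psi,\cR)+O(\lambda^{-2}d_j^2).
$$
By \eqref{eq:T2}, $|\psi||\cR|\lesssim\omega^2|\eps|^2+\omega|\eps|^{2+2/N}$. So by Lemma \ref{L:summable} the integral of the right-hand side over $I_j$ is at most $Cd_j^2$, which is summable. Since $(\psi,\eps)$ is bounded, the lemma follows.
\end{proof}

\subsection{Regularity in time}

For $J\geq1$ we put
$$
I:=[0,t_J],\qquad\Sigma_J:=\sum_{j\leq J}\lambda_j^{-4}d_j^2,\qquad h:=c_0\,d_J\Sigma_J^{-1/2}.
$$
Since $h\leq c_0\lambda_J^2$, Lemma \ref{L:monotone} lets us fix $c_0>0$ so that $h\leq\min_{j\leq J}\lambda_j^2$. Thus $[t,t+h]\subset I_j\cup I_{j+1}$ if $t\in I_j$ and $j<J$. On $I\times\R^N$ we use the norms
$$
\|z\|_\cY:=\|\omega z\|_{L^2(I)}+\|z\|_{L^q(I)},\qquad\|g\|_{\cY'}:=\inf_{g=\omega g_1+g_2}\big(\|g_1\|_{L^2(I)}+\|g_2\|_{L^{q'}(I)}\big).
$$
Note that $\cY'\subset L^2L^{2_*}+L^{q'}$, because $\Omega\in L^N$.

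\begin{Lem}\label{L:time}
For $0<\tau\leq h$, let $z_\tau:=\eps(\cdot+\tau)-\eps$ and $g_\tau:=G(\cdot+\tau)-G$. Then, uniformly in $J$ and $\tau$,
$$
\|z_\tau\|_{L^\infty L^2(I)}+\|z_\tau\|_\cY+\|g_\tau\|_{\cY'}\lesssim d_J.
$$
\end{Lem}

\begin{proof}
We drop the index $\tau$, so that $i\partial_tz=Hz+g$. Put $\eps^+:=\eps(\cdot+\tau)$ and $A:=\|\omega z\|_{L^2(I)}+d_J$.

\textbf{Step 1.} \textit{The source.} On $I_j$ we have $|\partial_tP|\lesssim\lambda^{-2}\langle y\rangle|P|$ and $|\partial_tM|\lesssim\lambda^{-4}d_j\langle y\rangle^2|P|$. In \eqref{eq:eps} we vary first $\eps$, and then $P$ and $M$. By \eqref{eq:T3} and Lemma \ref{L:Q}(a),
$$
|g|\lesssim\big(\omega^2+|\eps|^{\frac4N}+|\eps^+|^{\frac4N}\big)|z|+h\lambda_j^{-2}\omega\big(\omega|\eps^+|+|\eps^+|^{q/2}\big)+|M(\cdot+\tau)-M|.
$$
After division by $\omega$, the last two terms have norm $O(h\lambda_j^{-2}d_j)$ in $L^2(I_j)$, hence $O(h\Sigma_J^{1/2})=O(d_J)$ in $L^2(I)$. By Lemma \ref{L:summable}, $\|\eps\|^q_{L^q([0,T_+))}\lesssim\delta$. Therefore
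\begin{equation}\label{eq:source}
\|g\|_{\cY'}\lesssim A+\delta^{\frac2{N+2}}\|z\|_{L^q(I)}.
\end{equation}

\textbf{Step 2.} \textit{All the norms are controlled by $A$.} Let $R\geq10$ be a new free parameter and $D_R^2:=\int_I\xi(\Pi z)\,dt$. We have $\|z(t_J)\|_2\lesssim d_J$ and $\|\cB z\|_\cY\lesssim R\|z\|_\cY$. So \eqref{eq:pairing} and \eqref{eq:virial} give, uniformly in $R$,
$$
\|z\|_{L^\infty L^2}^2+R^{-1}D_R^2\lesssim d_J^2+\|z\|_\cY\|g\|_{\cY'}.
$$
By \eqref{eq:endpoint} and \eqref{eq:Lq} with $R=10$, we have $\|z\|_{L^q(I)}\lesssim\|z\|_{L^\infty L^2}+D_{10}+\|g\|_{\cY'}$. We insert \eqref{eq:source} and absorb $\|z\|_{L^q(I)}$ by Young's inequality. For small $\delta$, independent of $R$, we obtain
\begin{equation}\label{eq:byA}
\|z\|_{L^\infty L^2}+\|z\|_\cY+\|g\|_{\cY'}+R^{-1/2}D_R\lesssim A.
\end{equation}

\textbf{Step 3.} \textit{$A\lesssim d_J$.} Apply the rescaled Lemma \ref{L:Ehrling}, with $\eta=1/R$, to $\Pi z$, and apply \eqref{eq:vw} to $z-\Pi z$. For a.e. $t$ we get
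$$
\|\omega z\|_2\leq2R^{-1}\xi(\Pi z)^{1/2}+\lambda^{-1}\sum_i\big|\big(z,(\Pi^*\psi_i)_\lambda\big)\big|.
$$
Each $\psi=\Pi^*\psi_i$ lies in $D(H)\cap L^{2^*}$. So by \eqref{eq:eps}, for $t\in I_j$,
$$
|(z(t),\psi_{\lambda(t)})|\leq C_R\int_t^{t+h}\lambda_j^{-2}\|\eps(s)\|_2+\lambda_j^{-1}\|G(s)\|_{2_*}\,ds.
$$
By \eqref{eq:cubic}, the $L^2$ norm of this function of $t\in I_j$ is at most $C_Rh\lambda_j^{-1}d_j$. Summing the squares over $j$ and using \eqref{eq:byA}, we get
$$
\|\omega z\|_{L^2(I)}\leq CR^{-1/2}A+C_Rh\Sigma_J^{1/2}\leq CR^{-1/2}A+C_Rd_J.
$$
It remains to fix $R$ large.
\end{proof}

\subsection{Almost conservation of the energy}

\begin{Lem}\label{L:energy}
$\liminf_{J\to\infty}d_J^2\Sigma_J>0$.
\end{Lem}

\begin{proof}
Write $\tilde f(t):=h^{-1}\int_0^hf(t+\tau)\,d\tau$ and put $u_h:=P+\tilde\eps$. We have $\partial_t\tilde\eps=z_h/h\in S(I)$, and $H\tilde\eps=i\partial_t\tilde\eps-\tilde G$ is continuous with values in $L^2+L^{q'}\subset(X^1)^*$. Hence $u_h\in C(I;X^1)$, and the function
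$$
\cE:=E(u_h)+\tfrac12\lambda^{-2}\big(\|u_h\|_2^2-\|Q\|_2^2\big)
$$
is absolutely continuous on $I$. Moreover,
$$
i\partial_tu_h=Hu_h+F(u_h)+\rho,\qquad\rho:=\tilde G-G+F(u)-F(u_h).
$$
It follows that
\begin{equation}\label{eq:dE}
\cE'=-\big(\rho,\partial_tu_h-i\lambda^{-2}u_h\big)-\lambda^{-3}\lambda'\big(\|u_h\|_2^2-\|u\|_2^2\big).
\end{equation}

The functions $u_h-u=\tilde\eps-\eps$ and $\tilde G-G$ are averages of $z_\tau$ and $g_\tau$. By Lemma \ref{L:time}, $u_h-u$ is $O(d_J)$ in $L^\infty L^2\cap\cY$, and $\|\rho\|_{\cY'}\lesssim d_J$. By the same lemma and \eqref{eq:local},
$$
\partial_tu_h-i\lambda^{-2}u_h=h^{-1}z_h+iM-i\lambda^{-2}\tilde\eps
$$
has norm $O(\Sigma_J^{1/2})$ in $\cY$. On $I_j$ the last term of \eqref{eq:dE} is bounded by
$$
C\lambda_j^{-4}d_j\big(\lambda_j\|\omega(u_h-u)\|_2+d_j\|u_h-u\|_2\big).
$$
By the Cauchy-Schwarz inequality and $\sum d_j^2\lesssim1$, we conclude that $\int_I|\cE'|\,dt\lesssim d_J\Sigma_J^{1/2}$.

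Now consider $t=t_J$. The function $P$ is a critical point of $E+\frac12\lambda^{-2}\|\cdot\|_2^2$, $E(P)=0$, and $\|\cdot\|_q^q$ is convex. Hence $2\cE\leq\xi(\tilde\eps)+\lambda^{-2}\|\tilde\eps\|_2^2$. Furthermore,
$$
\xi(\tilde\eps)=(ih^{-1}z_h-\tilde G,\tilde\eps)\lesssim h^{-1}d_J^2+h^{-1}\|G\|_{L^{q'}(I_J)}\|\eps\|_{L^q(I_J)}\lesssim h^{-1}d_J^2.
$$
Since $h\leq\lambda_J^2$, we get $\cE(t_J)\leq Cd_J\Sigma_J^{1/2}$. Therefore $\cE(0)\leq Cd_J\Sigma_J^{1/2}$.

As $J\to\infty$ we have $h\to0$, so $u_h(0)\to u_0$ in $L^2$. Since $d(u_0)>0$, we may apply Lemma \ref{L:gap} to $u_h(0)$ normalized to have the norm of $Q$. With \eqref{eq:GN} this gives $E(u_h(0))\geq c\,\xi(u_h(0))$ for some $c>0$ and all large $J$. If $d_J^2\Sigma_J\to0$ along a subsequence, then $\xi(u_h(0))\to0$ along it. By \eqref{eq:GN} this forces $u_0=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:trapped}]
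Constants may now depend on $u$. Put $\ell_i:=\lambda_{2^{i+1}}^2$. We sum the inequality $d_J^2\Sigma_J\gtrsim1$ over $2^k\leq J<2^{k+1}$. Lemmas \ref{L:summable} and \ref{L:monotone} give
$$
4^k\lesssim\Sigma_{2^{k+1}-1}\lesssim\sum_{i\leq k}2^{-i}\ell_i^{-2}\lesssim\max_{i\leq k}2^{-i/2}\ell_i^{-2}.
$$
So for each $k$ there is $i(k)\leq k$ with $2^k\ell_{i(k)}\lesssim2^{-i(k)/4}$. Using Lemma \ref{L:monotone} again and summing geometric series,
$$
T_+=\sum_j\lambda_j^2\lesssim1+\sum_k2^k\ell_k\lesssim1+\sum_i\ \sum_{k:\,i(k)=i}2^k\ell_i\lesssim1+\sum_i2^{-i/4}<\infty.
$$
Finally, $d_j\to0$. By \eqref{eq:steps}, $\lambda_{j+1}/\lambda_j\to1$, and hence $\lambda_j^2/\sum_{k>j}\lambda_k^2\to0$.
\end{proof}

\section{Classification of minimal-mass solutions}\label{sect:7}

\begin{proof}[Proof of Theorem \ref{Th:Main1}]
The three alternatives exclude each other by (W1). By Theorem \ref{Th:Main2}, and since $e^{it}Q$ does not scatter, $m_c=\|Q\|_2$. So $m_c<m_\infty$ by \eqref{eq:strict}. We may assume that $\|u_0\|_2=\|Q\|_2$ and that neither (a) nor (b) holds. By uniqueness, $d(u(t))>0$ for all $t$. Let $\delta$ be as in Proposition \ref{P:trapped}.

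\textbf{Step 1.} \textit{Any maximal solution of this mass with $0<d(u(t))\leq\delta$ for $t$ close to $T_+$ has the form (c).} By Proposition \ref{P:trapped}, $T:=T_+<\infty$. Define $\hat u$ by \eqref{eq:pc}. It is a solution for all large times, and
$$
d\Big(\hat u\Big(\frac1{T-t}\Big)\Big)\leq\|u(t)-e^{i\gamma(t)}Q_{\lambda(t)}\|_2+\Big\|\Big(e^{\frac{i\lambda(t)^2|x|^2}{4(T-t)}}-1\Big)Q\Big\|_2\to0\quad\mbox{as }t\to T.
$$
Since $\hat u$ does not blow up in finite time, Proposition \ref{P:trapped} shows that $d(\hat u)$ vanishes at some time. So $\hat u$ is a standing wave as in (b), and $u$ has the form (c).

\textbf{Step 2.} \textit{There are $t_n\to T_+$ with $d(u(t_n))\to0$.} Otherwise $d(u(t))$ is bounded away from zero on $[0,T_+)$. By Corollary \ref{C:ap}, $u$ is almost periodic. So $\Pi u(t)\to u(t)$ in $L^2$ as $R\to\infty$, uniformly in $t\in[0,T_+)$. By Lemma \ref{L:gap} the hypothesis of Proposition \ref{P:rigidity} holds. Thus $u$ scatters forward, a contradiction.

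\textbf{Step 3.} \textit{$d(u(t))\leq\delta$ for $t$ close to $T_+$.} If not, then by Step 2 there are $\tau_n<t_n$ with
$$
\tau_n\to T_+,\qquad d(u(\tau_n))=\delta,\qquad d(u(t))\leq\delta\quad\mbox{on }[\tau_n,t_n].
$$
By Theorem \ref{Th:PS}, along a subsequence the solutions $u_n(t):=U_{s_n}u(\tau_n+e^{2s_n}t)$ converge in $L^2$ at $t=0$, for suitable $s_n$. Let $u_*$ be the maximal solution whose initial value is the limit. Then $d(u_*(0))=\delta$, so $d(u_*(t))$ never vanishes. By (W3), $u_n\to u_*$ in $L^2$, locally uniformly on the interval of existence of $u_*$.

Put $t_n':=e^{-2s_n}(t_n-\tau_n)$. Since $d(u_n(t_n'))\to0$, these times have no accumulation point in $[0,T_+(u_*))$. Hence $d(u_*(t))\leq\delta$ on that interval. By Step 1, $u_*$ has the form (c), and so $\|u_*\|_{L^q((-\infty,0])}<\infty$. By (W3), the functions $u_n$ are bounded in $L^q((-\infty,0])$ for large $n$. This contradicts $\|u\|_{L^q([0,\tau_n])}\to\infty$.

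Steps 1 and 3 show that (c) holds.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BV} P. B\'egout, A. Vargas, \textit{Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{BL} H. Berestycki, P.-L. Lions, \textit{Nonlinear scalar field equations, I. Existence of a ground state}, Arch. Rational Mech. Anal. 82 (1983).

\bibitem{BS} B. Bieganowski, D. Strzelecki, \textit{Nonlinear scalar field equations with a critical Hardy potential}, arXiv:2511.15668.

\bibitem{BS2} B. Bieganowski, D. Strzelecki, \textit{Note on the multiplicity of solutions for nonlinear scalar field equations with a critical inverse-square potential}, arXiv:2601.15003.

\bibitem{BPST} N. Burq, F. Planchon, J. Stalker, A. S. Tahvildar-Zadeh, \textit{Strichartz estimates for the wave and Schr\"odinger equations with the inverse-square potential}, J. Funct. Anal. 203 (2003).

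\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai, \textit{Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. 39 (2007/08).

\bibitem{CK} M. Christ, A. Kiselev, \textit{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).

\bibitem{CG} E. Csobo, F. Genoud, \textit{Minimal mass blow-up solutions for the $L^2$ critical NLS with inverse-square potential}, Nonlinear Anal. 168 (2018).

\bibitem{D1} B. Dodson, \textit{Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d\geq3$}, J. Amer. Math. Soc. 25 (2012).

\bibitem{D2} B. Dodson, \textit{Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state}, Adv. Math. 285 (2015).

\bibitem{D3} B. Dodson, \textit{A determination of the blowup solutions to the focusing, quintic NLS with mass equal to the mass of the soliton}, arXiv:2104.11690.

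\bibitem{D4} B. Dodson, \textit{A determination of the blowup solutions to the focusing NLS with mass equal to the mass of the soliton}, arXiv:2106.02723.

\bibitem{Frank} R. L. Frank, \textit{A simple proof of Hardy-Lieb-Thirring inequalities}, Comm. Math. Phys. 290 (2009).

\bibitem{Sub} \textit{Global well-posedness and scattering for the mass-critical NLS with an inverse-square potential}, preprint, arXiv:2612.07336.

\bibitem{KT} M. Keel, T. Tao, \textit{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).

\bibitem{KM} C. E. Kenig, F. Merle, \textit{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. 166 (2006).

\bibitem{KLVZ} R. Killip, D. Li, M. Visan, X. Zhang, \textit{Characterization of minimal-mass blowup solutions to the focusing mass-critical NLS}, SIAM J. Math. Anal. 41 (2009).

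\bibitem{KMVZZ} R. Killip, C. Miao, M. Visan, J. Zhang, J. Zheng, \textit{The energy-critical NLS with inverse-square potential}, Discrete Contin. Dyn. Syst. 37 (2017).

\bibitem{KV} R. Killip, M. Visan, \textit{Nonlinear Schr\"odinger equations at critical regularity}, in: Evolution Equations, Clay Math. Proc. 17, Amer. Math. Soc., 2013.

\bibitem{LZ} D. Li, X. Zhang, \textit{On the rigidity of solitary waves for the focusing mass-critical NLS in dimensions $d\geq2$}, arXiv:0902.0802.

\bibitem{Liu} X. Liu, \textit{Classification of threshold dynamics for the focusing mass-critical inhomogeneous NLS}, arXiv:2610.38285.

\bibitem{MMZ} Z. Ma, C. Miao, J. Zheng, \textit{Classification of minimal-mass blowup solutions to the mass-critical Hartree equation at the $L^2$-critical level}, arXiv:2610.15460.

\bibitem{Merle} F. Merle, \textit{Determination of blow-up solutions with minimal mass for nonlinear Schr\"odinger equations with critical power}, Duke Math. J. 69 (1993).

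\bibitem{MR} F. Merle, P. Rapha\"el, \textit{The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr\"odinger equation}, Ann. of Math. 161 (2005).

\bibitem{Miz} H. Mizutani, \textit{Remarks on endpoint Strichartz estimates for Schr\"odinger equations with the critical inverse-square potential}, J. Differential Equations 263 (2017).

\bibitem{MNN} D. Mukherjee, P. T. Nam, P.-T. Nguyen, \textit{Uniqueness of ground state and minimal-mass blow-up solutions for focusing NLS with Hardy potential}, J. Funct. Anal. 281 (2021); arXiv:1907.06964.

\bibitem{RS} I. Rodnianski, W. Schlag, \textit{Time decay for solutions of Schr\"odinger equations with rough and time-dependent potentials}, Invent. Math. 155 (2004).

\bibitem{Soffer} A. Soffer, \textit{Monotonic local decay estimates}, preprint (2011).

\bibitem{Suzuki} T. Suzuki, \textit{Solvability of nonlinear Schr\"odinger equations with some critical singular potential via generalized Hardy-Rellich inequalities}, Funkcial. Ekvac. 59 (2016).

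\bibitem{TVZ} T. Tao, M. Visan, X. Zhang, \textit{Minimal-mass blowup solutions of the mass-critical NLS}, Forum Math. 20 (2008).

\bibitem{Weinstein} M. I. Weinstein, \textit{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983).

\end{thebibliography}

\end{document}
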